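\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\CP{\mathbb{C}P}
\newcommand\HP{\mathbb{H}P}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Diff}{Diff}

\theoremstyle{plain}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Exotic projective spaces of positive curvature and exotic spheres of almost non-negative curvature}
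\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct metrics of positive sectional curvature on manifolds which are homeomorphic but not diffeomorphic to $\CP^4$ and $\CP^5$. They come from a connected sum theorem for compact rank one symmetric spaces, which rests on the fact that certain exotic diffeomorphisms preserve the component of the round metric in the space of positively curved metrics. We also show that in every dimension $8k+3$, at least half of all homotopy spheres bounding parallelizable manifolds admit almost non-negative sectional curvature.
\end{abstract}

\section{Introduction}

The subject of this paper is the interplay between exotic smooth structures and lower bounds on the sectional curvature. For $n\ge7$ let $\Theta_n$ be the group of homotopy $n$-spheres. We identify it with $\pi_0\Diff^+(S^{n-1})$ by sending $\phi$ to $D^n\cup_\phi D^n$. All the diffeomorphisms that we use move points along the orbits of a linear group action. The basic examples are the following.

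\begin{definition}\label{twist}
Let $S^3$ act orthogonally on a vector space $V$ of dimension $n-1$. A \emph{twist} is a smooth map $\alpha\colon V\to S^3$ which equals $1$ outside a compact set and satisfies $\alpha(gx)=g\alpha(x)g^{-1}$. It defines a diffeomorphism $\hat\alpha(x)=\alpha(x)x$ of $S^{n-1}=V\cup\{\infty\}$, with inverse $x\mapsto\alpha(x)^{-1}x$. We write $\mathcal S_n\subset\Theta_n$ for the subgroup generated by these diffeomorphisms, for all $V$ and $\alpha$.
\end{definition}

The same formula makes sense for any equivariant map $\alpha$ from a linear $S^3$-sphere $S^{n-1}$ to $S^3$. The resulting homotopy spheres are known as \emph{star spheres}. If $S^{n-1}$ contains a fixed point, then the star sphere lies in $\mathcal S_n$. Indeed, $\alpha=\pm1$ at that point, replacing $\alpha$ by $-\alpha$ changes $\hat\alpha$ by a rotation, and an equivariant homotopy makes $\alpha$ constant nearby. This covers a generator of $\Theta_7$ \cite{DMR}, as well as Speran\c{c}a's models \cite{Sp} for the exotic $8$-sphere $\Sigma^8$ and for a homotopy sphere $\Sigma^{10}$ of order three. Hence
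\begin{equation}\label{low}
\mathcal S_7=\Theta_7\cong\Z/28,\qquad \mathcal S_8=\Theta_8\cong\Z/2,\qquad \Z/3\subset\mathcal S_{10}.
\end{equation}

Our purpose is twofold. Reiser and Wraith \cite{RW} extended the gluing theorem of Perelman \cite{Pe} to intermediate curvatures, including positive sectional curvature. We use the latter case to transfer exotic smooth structures to positively curved manifolds other than spheres. We then pass from $S^3$ to the groups $Sp(k)$. This weakens the curvature bound, but reaches a subgroup of index two in $bP_{8k+4}$ for every $k$.

We start with positive curvature. Let $\mathcal P_d$ be the path component of the round metric $ds_d^2$ in the space of metrics of positive sectional curvature on $S^d$.

\begin{theoremAlph}\label{main}
Let $n\ge7$ and $\Sigma=D^n\cup_\phi D^n\in\mathcal S_n$.
\begin{enumerate}
\item The diffeomorphism $\phi$ preserves $\mathcal P_{n-1}$.
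\item For every compact rank one symmetric space $M^n$, the connected sum $M\#\Sigma$ admits a metric of positive sectional curvature.
\end{enumerate}
\end{theoremAlph}

\begin{corollaryAlph}\label{CP}
The manifolds $\CP^4\#\Sigma^8$ and $\CP^5\#\Sigma^{10}$ admit metrics of positive sectional curvature. They are homeomorphic, but not diffeomorphic, to $\CP^4$ and $\CP^5$.
\end{corollaryAlph}

We are not aware of earlier examples of positively curved exotic complex projective spaces. For spheres there has been much recent progress. He, Liu and Yau \cite{HLY} proved that all homotopy $7$-spheres have positive sectional curvature. Further examples were found in \cite{GG1,CDZ,CDN}. Galaz-Garc\'ia \cite{GG2} then treated all star spheres, obtaining exotic examples in infinitely many dimensions, and observed that the star spheres of one fixed representation are closed under connected sum. These results are based on gluing two positively curved discs with matching boundaries.

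The idea of using a connection metric with fibres of varying size on an $S^3$-bundle is taken from that work. What is new in Theorem \ref{main} is the isotopy in (i), which takes place one dimension lower. It produces a positively curved disc with convex boundary whose boundary is marked by $\phi$, and such a disc can be inserted into other manifolds. It also allows different representations to be combined.

Part (i) has a consequence for moduli spaces. Let $\Diff_{x_0}(S^d)$ be the group of diffeomorphisms which fix a point $x_0$ and its tangent space. The \emph{observer moduli space} $\mathcal M^{sec>0}_{x_0}(S^d)$ is the quotient of the space of positively curved metrics by the free action of this group.

\begin{corollaryAlph}\label{obs}
The image of the monodromy map $\pi_1\bigl(\mathcal M^{sec>0}_{x_0}(S^{n-1}),[ds^2_{n-1}]\bigr)\to\Theta_n$ contains $\mathcal S_n$. In particular, each of the $28$ oriented $S^6$-bundles over the circle admits a fibrewise metric of positive sectional curvature.
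\end{corollaryAlph}

In contrast, a sphere bundle with a strictly $1/4$-pinched fibrewise metric is linear \cite{FGKO}. The moduli space theorem in \cite{RW} concerns higher homotopy groups, but only for the weaker conditions $Ric_k>0$ with $k$ larger than half the dimension.

We turn to the second result. A closed manifold has \emph{almost non-negative sectional curvature} if for every $\epsilon>0$ it admits a metric with $sec\cdot\mathrm{diam}^2\ge-\epsilon$. The homotopy spheres of dimension $4m-1$ which bound parallelizable manifolds form a finite cyclic group $bP_{4m}$ of even order \cite{KM}.

\begin{theoremAlph}\label{almost}
Let $k\ge1$. Every homotopy sphere in the index two subgroup $2\,bP_{8k+4}$ of $bP_{8k+4}$ admits $Sp(k)$-invariant metrics of almost non-negative sectional curvature.
\end{theoremAlph}

This gives $496$ oriented smooth structures in dimension $11$ and $130816$ in dimension $19$, and the number grows faster than exponentially in $k$. Wraith \cite{Wr} showed that all spheres in $bP_{4m}$ have positive Ricci curvature. Lower sectional curvature bounds were known for special families only. These are the $7$-spheres \cite{GZ,GKS}, the Kervaire spheres \cite{ST}, the sphere bundles in dimension $15$ \cite{SW}, and star spheres, also for other groups \cite{CS}. To our knowledge, no earlier result covers a subgroup of bounded index in infinitely many of the groups $bP_{4m}$.

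The curvature bound in Theorem \ref{almost} comes from the lifting theorem of Searle and Wilhelm \cite{SW}. Our contribution is to show that all these spheres carry actions whose orbit space is isometric to that of a linear action. The actions are biaxial, of the type studied by Bredon \cite{Br} and Davis--Hsiang \cite{DH}. Their construction is a variant of the knot product of Kauffman--Neumann \cite{KN}, and the signature computation follows the idea of geometric periodicity in \cite{CW}. We do not obtain non-negative curvature on these spheres. The method also does not reach odd multiples of the generator, or the dimensions $8k+7$.

Section \ref{pos} contains the proof of Theorem \ref{main}. The curvature estimates are in Subsection \ref{estimates}, the isotopy is in Subsection \ref{isotopy}, and the gluing and Corollaries \ref{CP} and \ref{obs} are in Subsection \ref{gluing}. Theorem \ref{almost} is proved in Section \ref{an}, which is independent of Section \ref{pos}.

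\section{Proof of Theorem \ref{main}}\label{pos}

Put $d=n-1$ and fix a twist $\alpha\colon V\to S^3$. View $S^d$ as the unit sphere in $V\oplus\R$, whose two poles are fixed points. After conjugating by a radial diffeomorphism, we may assume that $\alpha=1$ outside the interior of the ball $B$ of radius $\pi/3$ about the south pole. We use base metrics
\[
g_f=dt^2+f(t)^2ds^2_{d-1},
\]
where $t$ is the distance from the north pole. The southern hemisphere will always be a unit round hemisphere.

On $S^d\times S^3$ consider the free action $g\star(x,k)=(gx,gk)$. The map $(x,k)\mapsto k^{-1}x$ identifies the quotient with $S^d$. Give $S^3$ its unit round metric. For $s\in[0,1]$ set
\[
\theta_s=k^{-1}dk+s\,k^{-1}(\alpha^{-1}d\alpha)k,\qquad G_s=g_f+\epsilon^2|\theta_s|^2 .
\]
The form $\theta_s$ is a connection on the trivial principal bundle. It is $\star$-invariant because $\alpha$ is equivariant. Hence for any function $\psi=\psi(t)$ the metric $e^{2\epsilon^2\psi}G_s$ descends to a metric $\bar g_s$ on $S^d$.

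The map $(x,k)\mapsto(x,\alpha(x)k)$ commutes with $\star$, pulls $\theta_0$ back to $\theta_1$, and induces $\hat\alpha^{-1}$ on the quotient. Therefore
\begin{equation}\label{ends}
\bar g_1=(\hat\alpha^{-1})^*\bar g_0 .
\end{equation}
We will choose $f$, $\psi$ and $\epsilon$ so that all $\bar g_s$ are positively curved. By O'Neill's formula, it suffices that $e^{2\epsilon^2\psi}G_s$ has positive curvature on planes orthogonal to the $\star$-orbits.

\subsection{The curvature estimates}\label{estimates}

The words horizontal and vertical refer to the projection $S^d\times S^3\to S^d$ and the connection $\theta_s$. Let a plane $\omega$ be spanned by $G_s$-orthonormal vectors $X+U$ and $Y+U'$, with $X,Y$ horizontal and $U,U'$ vertical. As a unit bivector,
\[
\omega=a+b+c,\qquad a=X\wedge Y,\quad b=X\wedge U'-Y\wedge U,\quad c=U\wedge U'.
\]
We have $|a|^2+|b|^2+|c|^2=1$ and $|X|^2+|Y|^2=2|a|^2+|b|^2$. Let $K(\omega)$ be the sectional curvature for $G_s$. By the formula for a conformal change, the curvature of $\omega$ for $e^{2\epsilon^2\psi}G_s$ is positive if
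\begin{equation}\label{conf}
Q(\omega):=K(\omega)-\epsilon^2\tr_\omega\Hess^{G_s}\psi-\epsilon^4|d\psi|^2>0 .
\end{equation}

\begin{lemma}\label{south}
There is a constant $\Lambda>0$, depending only on $\alpha$, with the following property. If $\Hess\psi\le-\Lambda$ on $B$, then for all sufficiently small $\epsilon$ and all $s\in[0,1]$ we have $Q>0$ on every plane over $B$.
\end{lemma}

\begin{proof}
The fibres of $G_s$ are totally geodesic and have curvature $\epsilon^{-2}$. Let $\Omega$ be the curvature of $\theta_s$. Write a vertical vector $U$ as $\epsilon^{-1}$ times the action field of an element $u$ of the Lie algebra, so that $|u|=|U|$. For unit horizontal vectors $X_i$ and unit vertical vectors $U_i$, O'Neill's equations (see \cite[Chapter 9]{Bes} or \cite{CDR}) give
\begin{align*}
R(X_1,X_2,X_3,X_4)&=R^{B}(X_1,X_2,X_3,X_4)+O(\epsilon^2), & R(X_1,X_2,X_3,U_1)&=O(\epsilon),\\
R(X_1,U_1,X_2,U_2)&=\pm\tfrac14\langle\Omega(X_1,X_2),[u_1,u_2]\rangle+O(\epsilon^2), & R(X_1,X_2,U_1,U_2)&=O(1),
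\end{align*}
and $R(X_1,U_1,U_2,U_3)=0$. The error terms depend only on $\Omega$ and its first derivative.

The term involving $\langle\Omega(X_1,X_2),[u_1,u_2]\rangle$ is antisymmetric in both pairs of arguments. Its contribution to the value of the curvature operator on $b$ is therefore a multiple of $\langle\Omega(X,Y),[u,u']\rangle$, which is $O(|a||c|)$. Since $B$ has curvature $1$, there is a constant $C_1=C_1(\alpha)$ such that
\begin{align*}
K(\omega)&\ge|a|^2+\epsilon^{-2}|c|^2-C_1\bigl(|a||c|+\epsilon|a||b|+\epsilon^2\bigr)\\
&\ge\tfrac12|a|^2+(\epsilon^{-2}-C_1^2)|c|^2-(C_1+C_1^2)\epsilon^2 .
\end{align*}

The horizontal block of $\Hess^{G_s}\psi$ is the Hessian on the base. Its vertical block vanishes, and its mixed block is $O(\epsilon)$. Thus
\[
-\epsilon^2\tr_\omega\Hess^{G_s}\psi\ge\Lambda\epsilon^2(2|a|^2+|b|^2)-O(\epsilon^3).
\]
Take $\Lambda=C_1+C_1^2+1$. For small $\epsilon$, the coefficients of $|a|^2$, $|b|^2$ and $|c|^2$ in the sum of the two estimates are all at least $\Lambda\epsilon^2$. Hence $Q(\omega)\ge\epsilon^2-O(\epsilon^3)>0$.
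\end{proof}

A function on a closed manifold cannot be strictly concave everywhere. The next lemma shows how much convexity can be tolerated where the connection is trivial. Choose $\ell$ such that for each unit vector in the Lie algebra of $S^3$, the associated Killing field on the unit sphere of $V$ has length at most $\ell$. We write $x_+=\max\{x,0\}$.

\begin{lemma}\label{north}
Suppose that the inequalities
\begin{equation}\label{ineq}
-\frac{f''}{f}>\ell^2f^2(\psi'')_+,\qquad \frac{1-f'^2}{f^2}>2\ell^2f\,(\psi'f')_+
\end{equation}
hold on all of $S^d$, including the poles in the limit. Then, for all sufficiently small $\epsilon$, we have $Q>0$ on all planes which are orthogonal to the $\star$-orbits and lie over an open set where $\theta_s=\theta_0$.
\end{lemma}

\begin{proof}
Over such a set $G_s$ is a product metric. Let $\kappa$ be the linear map which sends an element of the Lie algebra to the value of its Killing field on $S^d$. Then $|\kappa|\le\ell f$ and $\kappa^*\partial_t=0$. Up to an isometric identification of the vertical space with the Lie algebra, the vectors orthogonal to the $\star$-orbit are $X-\epsilon^{-1}\kappa^*X$. In particular $a\ne0$, and
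\[
b=-\epsilon^{-1}(X\wedge\kappa^*Y-Y\wedge\kappa^*X)
\]
depends linearly on $a$.

Split $a=a_1+a_2$ and $b=b_1+b_2$, where $a_1$ and $b_1$ are the components containing $\partial_t$. Then $b_i$ is the image of $a_i$ under this linear map, so
\[
\epsilon|b_1|\le\ell f|a_1|,\qquad \epsilon|b_2|\le\sqrt2\,\ell f|a_2| .
\]
Moreover,
\begin{align*}
K(\omega)&=-\frac{f''}{f}|a_1|^2+\frac{1-f'^2}{f^2}|a_2|^2+\epsilon^{-2}|c|^2,\\
\tr_\omega\Hess^{G_s}\psi&=\psi''\bigl(|a_1|^2+|b_1|^2\bigr)+\frac{\psi'f'}{f}\bigl(|a_1|^2+2|a_2|^2+|b_2|^2\bigr).
\end{align*}
The bounds on $b$ also give $\epsilon^4=\epsilon^4(|a|^2+|b|^2+|c|^2)=O(\epsilon^2)(|a|^2+|c|^2)$. Substituting in \eqref{conf} yields
\begin{align*}
Q(\omega)\ge{}&\Bigl(-\frac{f''}{f}-\ell^2f^2(\psi'')_+\Bigr)|a_1|^2+\Bigl(\frac{1-f'^2}{f^2}-2\ell^2f(\psi'f')_+\Bigr)|a_2|^2\\
&+\epsilon^{-2}|c|^2-O(\epsilon^2)(|a|^2+|c|^2).
\end{align*}
Both large brackets have a positive lower bound. The claim follows away from the poles, and at the poles by continuity.
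\end{proof}

\subsection{The isotopy}\label{isotopy}

\begin{lemma}\label{functions}
For every $\Lambda>0$ there are functions $f$ and $\psi$, defining a smooth metric and a smooth function on $S^d$, such that \eqref{ineq} holds and $\Hess\psi\le-\Lambda$ on $B$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. Starting at the north pole, set $f(t)=\delta\sin(t/\delta)$ until $f'=\delta$. We call this part the tip. It contains $[0,\delta]$. Continue $f$ with $f''<0$ and $0\le f'\le\delta$ so that it joins the warping function of the unit sphere just before the equator. This is possible for a suitable length of the interval. Thus $f\le1$, and the northern part is long and thin.

Fix a smooth odd non-decreasing function $\zeta$ with $\zeta=1$ on $[1,\infty)$. On the northern part put $\psi'=2\Lambda\,\zeta(t/\delta)$. On $B$ let $\psi$ be, up to an additive constant, $2\Lambda$ times the cosine of the distance to the south pole. Then $\Hess\psi\le-\Lambda$ on $B$. Between the equator and $B$ choose $\psi'$ smooth and non-increasing.

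On the tip, both left-hand sides of \eqref{ineq} equal $\delta^{-2}$, while both right-hand sides are $O(\delta)$. Outside the tip $\psi''\le0$, so the first inequality holds there. Between the tip and the equator, the left-hand side of the second inequality is at least $1-\delta^2$, and its right-hand side is at most $4\ell^2\Lambda\delta$. On the southern hemisphere $\psi'f'\le0$ and the left-hand side is $1$. Hence \eqref{ineq} holds once $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The diffeomorphisms which preserve $\mathcal P_d$ form a group, and this group is a union of isotopy classes. So it suffices to treat $\hat\alpha$. Choose $\Lambda$ by Lemma \ref{south}, then $f$ and $\psi$ by Lemma \ref{functions}, and finally choose $\epsilon$ small. Lemmas \ref{south} and \ref{north} show that all the metrics $\bar g_s$ are positively curved. In view of \eqref{ends}, it remains to show that $\bar g_0\in\mathcal P_d$.

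The inequalities \eqref{ineq} hold uniformly for $\lambda\psi$, $\lambda\in[0,1]$. For $s=0$, Lemma \ref{north} applies on the whole sphere. We can therefore deform $\psi$ to $0$, provided $\epsilon$ was chosen small enough. The resulting metric is a Cheeger deformation \cite{Ch} of the positively curved metric $g_f$. Letting $\epsilon\to\infty$ joins it to $g_f$ through positively curved metrics. Finally, rescale $g_f$ so that $t$ ranges over $[0,\pi]$ and interpolate linearly between its warping function and $\sin t$. This preserves strict concavity and the conditions at the poles, and ends at the round metric.
\end{proof}

\subsection{Gluing, and the proofs of Corollaries \ref{CP} and \ref{obs}}\label{gluing}

The sign of the second fundamental form $\II$ is chosen so that Euclidean balls have $\II>0$. We need the case $k=1$ of \cite[Theorem A]{RW}.

\begin{theorem}[Reiser--Wraith]\label{glue}
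Let two Riemannian manifolds of positive sectional curvature be glued by an isometry between compact boundary components, and suppose that the sum of the two second fundamental forms is positive semi-definite. Then the glued metric can be smoothed, in an arbitrarily small neighbourhood of the seam, to a metric of positive sectional curvature.
\end{theorem}

The next lemma is an analogue for sectional curvature of the neck in \cite{Pe}.

\begin{lemma}\label{disc}
Let $h\in\mathcal P_d$. There are $\kappa_0>0$ and a neighbourhood of $h$ in the space of metrics such that each $h'$ in this neighbourhood extends to a positively curved metric on $D^{d+1}$ with $\II\ge\kappa_0h'$.
\end{lemma}

\begin{proof}
Choose a smooth path $h_s$, $s\in[0,1]$, in $\mathcal P_d$ from $ds_d^2$ to $h'$, which is constant near its ends. For $h'$ near $h$ these paths can be chosen with uniform bounds on their derivatives and with a uniform lower curvature bound $c_0>0$. All constants below are then independent of $h'$.

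For small $\eta,\sigma>0$ put $T=e^{1/\eta}$ and $\rho=\sigma\sqrt t$. On $[1,T]\times S^d$ consider the metric
\[
dt^2+\rho^2\,h_{\eta\log t}.
\]
The shape operator $S$ of the slices satisfies $S=\frac1{2t}(I+O(\eta))$ and $S'=-\frac1{2t^2}(I+O(\eta))$. Let $X,Y$ be orthonormal vectors tangent to a slice. The Riccati, Codazzi and Gauss equations give
\[
K(X,\partial_t)=\frac{1+O(\eta)}{4t^2},\qquad R(Y,X,X,\partial_t)=O\Bigl(\frac{\eta}{t\rho}\Bigr),\qquad K(X,Y)\ge\frac{c_0}{\rho^2}-O\Bigl(\frac1{t^2}\Bigr).
\]
Since $\rho\le\sigma t$, the last expression is at least $c_0/(2\rho^2)$ for small $\sigma$. Every plane is spanned by $X$ and $\cos\vartheta\,Y+\sin\vartheta\,\partial_t$ for some such $X,Y$ and some angle $\vartheta$. For small $\eta$ we have $R(Y,X,X,\partial_t)^2<K(X,Y)K(X,\partial_t)$, so the metric is positively curved.

The boundary at $t=1$ is a round sphere of radius $\sigma$ with principal curvatures $-1/2$. By Theorem \ref{glue} we can close it off with a small ball in the unit sphere. The boundary at $t=T$ has metric $\sigma^2Th'$ and principal curvatures $1/(2T)$. After rescaling we obtain the claim with $\kappa_0=\sigma/(2\sqrt T)$.
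\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $p\in M$. The isotropy group at $p$ contains a subgroup $H$, equal to $SO(n)$, $SU(n/2)$, $Sp(n/4)$ or $Spin(9)$, which is transitive on the unit sphere $S^d\subset T_pM$. Let $h_\infty$ be the normal homogeneous metric on $S^d$ defined by a bi-invariant metric on $H$. It has positive sectional curvature \cite{Be}. Up to scaling, it is the limit of the Cheeger deformations of the round metric, so $h_\infty\in\mathcal P_d$.

In polar coordinates at $p$ write the metric of $M$ as $dr^2+h_r$. Let $g_\epsilon$ be its Cheeger deformation, obtained by scaling the metric on $H$ by $\epsilon^2$. It is positively curved, and in polar coordinates
\[
g_\epsilon=dr^2+\epsilon^2\bigl(h_\infty^{-1}+\epsilon^2h_r^{-1}\bigr)^{-1}.
\]
Fix a small $r>0$, and give $M\setminus B_r(p)$ the metric $\epsilon^{-2}g_\epsilon$. As $\epsilon\to0$, its boundary metric $h^\epsilon$ converges smoothly to $h_\infty$, and its principal curvatures are $O(\epsilon^3)$.

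By part (i), $\phi^*h_\infty\in\mathcal P_d$. So for small $\epsilon$, Lemma \ref{disc} extends $\phi^*h^\epsilon$ to a positively curved metric on $D^n$ whose principal curvatures are at least $\kappa_0$, with $\kappa_0$ independent of $\epsilon$. For small $\epsilon$ the sum of the two second fundamental forms is positive. Theorem \ref{glue} then gives a positively curved metric on
\[
D^n\cup_\phi\bigl(M\setminus B_r(p)\bigr)\cong M\#\Sigma. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{CP}]
The metrics exist by \eqref{low} and Theorem \ref{main}. Connected sum with a homotopy sphere does not change the homeomorphism type. Kawakubo \cite{Ka} proved that the inertia group of $\CP^m$ is trivial for $m\le8$. That is, if $\Sigma$ is exotic, then there is no orientation-preserving diffeomorphism $\CP^m\#\Sigma\to\CP^m$. An orientation-reversing one is excluded for $m=4$ by the signature. For $m=5$ it could be composed with complex conjugation to preserve the orientation.
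\end{proof}

\begin{proof}[Proof of Corollary \ref{obs}]
Take $x_0=\infty$, so that $\hat\alpha\in\Diff_{x_0}(S^{n-1})$. A path of positively curved metrics from $ds^2_{n-1}$ to $\hat\alpha^*ds^2_{n-1}$ projects to a loop in the observer moduli space with monodromy $\hat\alpha^{\pm1}$. More generally, a path from $ds_{n-1}^2$ to $\phi^*ds^2_{n-1}$ defines a fibrewise metric on the mapping torus of $\phi$. The last statement now follows from $\mathcal S_7=\Theta_7$.
\end{proof}

\section{Proof of Theorem \ref{almost}}\label{an}

The geometric input is the following case of \cite[Theorem B]{SW}.

\begin{theorem}[Searle--Wilhelm]\label{lift}
Let a compact connected Lie group $G$ act effectively and isometrically on a closed Riemannian manifold $M$. If $M/G$ has non-negative curvature in the sense of Alexandrov, then $M$ admits $G$-invariant metrics of almost non-negative sectional curvature.
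\end{theorem}

For a Euclidean space $E$ we write $S(E)$ and $D(E)$ for the unit sphere and the unit disc.

\begin{lemma}\label{orbit}
Let a compact connected Lie group $G$ act effectively and orthogonally on $E$. Let $\phi_x$, $x\in S^3$, be a smooth family of equivariant diffeomorphisms of $S(E)$, each of which maps every orbit to itself. Then
\[
\Sigma_\phi=\bigl(D^4\times S(E)\bigr)\cup_\phi\bigl(S^3\times D(E)\bigr)
\]
is homeomorphic to a sphere and admits $G$-invariant metrics of almost non-negative sectional curvature.
\end{lemma}

\begin{proof}
Coning extends $\phi$ to a homeomorphism of $S^3\times D(E)$, which gives the first claim.

Cover the round sphere $S(\R^4\oplus E)$ by the invariant open sets $O_1=\{Z\ne0\}$ and $O_2=\{x\ne0\}$, where $(x,Z)\in\R^4\oplus E$. Then $\Sigma_\phi$ is obtained by gluing $O_1$ to $O_2$ along their intersection by the map
\[
(x,Z)\mapsto\bigl(x,|Z|\,\phi_{x/|x|}(Z/|Z|)\bigr).
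\]
This map fixes every invariant function. Let $g_i$ be the round metric on $O_i\subset\Sigma_\phi$. For invariant functions $F_1,F_2$, the function $g_i^{-1}(dF_1,dF_2)$ is again invariant. It is therefore the same for $i=1$ and $i=2$ on the overlap.

Choose an invariant partition of unity $\chi_1,\chi_2$ and define an invariant metric $g$ by $g^{-1}=\chi_1g_1^{-1}+\chi_2g_2^{-1}$. It gives the same inner products between differentials of invariant functions. These inner products determine the quotient metric on the principal stratum, which is convex and dense in the orbit space. Hence $(\Sigma_\phi,g)/G$ is isometric to $S(\R^4\oplus E)/G$. This space has curvature at least $1$, and Theorem \ref{lift} applies.
\end{proof}

We will construct such a family $\phi$ together with a stably parallelizable manifold bounded by $\Sigma_\phi$.

\subsection{The representation}

Let $E$ be the space of quaternionic $k\times2$ matrices, so that $\dim E=8k$. Let $G=Sp(k)$ act by left multiplication. Let $W\cong\R^5$ be the space of traceless Hermitian quaternionic $2\times2$ matrices, normed so that $y\in W$ has eigenvalues $\pm|y|$. The group $Sp(2)$ acts on these spaces by
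\[
a\cdot Z=Za^{-1},\qquad a\cdot y=aya^{-1}.
\]
The first action commutes with that of $G$. The second is the standard action of $Spin(5)$ on $\R^5$. Define
\[
q\colon E\to W,\qquad q(Z)=2Z^*Z-|Z|^2I .
\]
This map is $G$-invariant and $Sp(2)$-equivariant. On $S(E)$ we have $Z^*Z=(I+q(Z))/2$. So the fibres of $q|_{S(E)}$ are exactly the $G$-orbits. Also $|q|\le1$ on $S(E)$, with equality exactly at the matrices of rank one.

For $|y|,|y'|<1$ and $a\in Sp(2)$, the formula
\begin{equation}\label{transport}
Z\longmapsto Z\,(I+y)^{-1/2}\,a^{-1}\,(I+y')^{1/2}
\end{equation}
defines a $G$-equivariant bijection from the fibre of $q|_{S(E)}$ over $y$ to the fibre over $y'$. If $y'=a\cdot y$, then \eqref{transport} reduces to $Z\mapsto a\cdot Z$, which also makes sense for $|y|=1$.

Letting $y'$ vary in \eqref{transport} shows that $q|_{S(E)}$ is a submersion at matrices of rank two. At a matrix $Z$ of rank one, equivariance shows that the image of its differential contains $T_{q(Z)}S(W)$.

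Let $Y=\HP^{2k}$ be the space of left quaternionic lines in $E\oplus\HH$. It is an $Sp(2)$-manifold of signature $1$, and it decomposes as
\[
Y=D(E)\cup Y_\infty,\qquad Y_\infty=\bigl(S(E)\times D(\HH)\bigr)/Sp(1).
\]
Here $Sp(1)$ acts on $E$ as the scalar matrices in $G$. Choose a smooth function $\beta\colon[0,\infty)\to[0,1]$ with $\beta(r)=r^2$ near $0$, with $\beta=1$ for $r\ge9/10$, and with $\beta'>0$ wherever $0<\beta<1$. The function $Z\mapsto\beta(|Z|)\,q(Z/|Z|)$ on $E$ extends to a smooth $Sp(2)$-equivariant map $q_Y\colon Y\to W$. On $Y_\infty$ it is induced by $q|_{S(E)}$.

\subsection{The spheres}

Fix $j\in\Z$. Let $P\to S^4=D_+\cup D_-$ be the principal $Sp(2)$-bundle whose clutching map is $24j$ times a generator of $\pi_3(Sp(2))\cong\Z$. Put $\xi=P\times_{Sp(2)}W$. A generator of $\pi_4(BSO(5))$ has first Pontryagin number $\pm2$, so
\begin{equation}\label{pont}
p_1(\xi)[S^4]=\pm48j .
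\end{equation}

The sphere bundle $S(\xi)$ is fibre homotopy trivial. Indeed, the evaluation fibration shows that $\pi_3$ of the space of self-equivalences of $S^4$ is
\[
\pi_7(S^4)/\langle[\iota_4,\iota_4]\rangle\cong\pi_8(S^5)\cong\Z/24 .
\]
Choose a smooth fibre homotopy equivalence $S^4\times S(W)\to S(\xi)$ which, over a neighbourhood of $D_-$, is induced by a section of $P$. Extend it radially, and smooth and perturb the extension near the zero section. This gives a smooth fibre-preserving map $h\colon S^4\times W\to\xi$ with the following properties.
\begin{enumerate}
\item Over a neighbourhood of $D_-$, the map $h$ is the linear isometry induced by the section of $P$.
\item For $|y|\ge1/2$ we have $h(x,y)=|y|\,h(x,y/|y|)$ and $|h(x,y)|=|y|$. For $|y|<1$ we have $|h(x,y)|<1$.
\item The map $h$ is transverse to the zero section.
\end{enumerate}

Let $\pi\colon\mathcal Y=P\times_{Sp(2)}Y\to S^4$ be the associated bundle. The map $q_Y$ induces a fibre-preserving map $\mathcal Y\to\xi$, which we denote by the same symbol. Define
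\[
X=\bigl\{(z,y)\in\mathcal Y\times W \bigm| h(\pi(z),y)=q_Y(z)\bigr\}.
\]

\begin{lemma}\label{regular}
The section $h-q_Y$ of $\pi^*\xi\to\mathcal Y\times W$ is transverse to the zero section, and $X$ is a closed manifold of dimension $8k+4$.
\end{lemma}

\begin{proof}
Since $|q_Y|\le1$, we have $|y|\le1$ on $X$, so $X$ is compact. If $z$ is the origin of $E$ in its fibre, transversality follows from (iii). Otherwise $z$ determines a non-zero matrix, up to a scalar. If this matrix has rank two, then the fibrewise differential of $q_Y$ is surjective.

If it has rank one, then the image of this differential contains the orthogonal complement of $q_Y(z)$. When $|q_Y(z)|<1$ it also contains the radial direction, since $\beta'>0$. When $|q_Y(z)|=1$ we have $|y|=1$, and the radial direction is supplied by $h$, by (ii).
\end{proof}

Trivialize $P$ over $D_+$. Over $D_+$ we can then regard $h$ as a map $D_+\times W\to W$. For $x\in S^3=\partial D_+$ it has the form $h(x,y)=\gamma(x)\cdot y$, with $\gamma\colon S^3\to Sp(2)$. Let $N\subset X$ be the subset
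\[
N=\bigl\{(x,y,Z)\in D_+\times W\times D(E)\bigm| h(x,y)=q_Y(Z)\bigr\}.
\]
It is a compact manifold with corners. Its two faces are $\partial_1N=\{|Z|=1\}$ and $\partial_2N=\{x\in S^3\}$. Here we use that $q_Y$ is independent of $|Z|$ near $|Z|=1$, and that $h$ is a linear isomorphism near $S^3$. As a regular level set in a parallelizable manifold, $N$ is stably parallelizable.

\begin{proposition}\label{boundary}
The boundary of $N$ is $G$-equivariantly diffeomorphic to $\Sigma_\phi$, for a family $\phi$ as in Lemma \ref{orbit}.
\end{proposition}

\begin{proof}
We first find a smooth map $b\colon D_+\times D(W)\to Sp(2)$ such that
\begin{equation}\label{b}
h(x,y)=b(x,y)\cdot y\qquad\text{for }|y|\ge1/2 .
\end{equation}
The map $Sp(2)\times S(W)\to S(W)\times S(W)$, $(a,y)\mapsto(a\cdot y,y)$, is a fibre bundle. Fix $x_0\in S^3$. On $\{x_0\}\times S(W)$, the map $(x,y)\mapsto(h(x,y),y)$ is lifted by the constant $a=\gamma(x_0)$. Since $D_+$ contracts to $x_0$, this lift extends to a map $b\colon D_+\times S(W)\to Sp(2)$, and $b$ is null-homotopic. Extend $b$ radially constant for $|y|\ge1/2$, and over the rest of $D(W)$ by a null-homotopy. By (ii), equation \eqref{b} holds.

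Now define $\Psi\colon D_+\times S(E)\to\partial_1N$ by $\Psi(x,Z)=(x,y,Z')$. Here $y=q(Z)$, and $Z'$ is the image of $Z$ under \eqref{transport} with $y'=h(x,y)$ and $a=b(x,y)$. By (ii), this is defined and smooth for $|y|<1$. For $|y|\ge1/2$ we have $Z'=b(x,y)\cdot Z$ by \eqref{b}, so $\Psi$ is also smooth at $|y|=1$. Interchanging $y$ and $y'$ and inverting $a$ gives a smooth inverse. Thus $\Psi$ is a $G$-equivariant diffeomorphism.

The other face is identified equivariantly with $S^3\times D(E)$ by
\[
(x,Z)\mapsto\bigl(x,\,q_Y(Z),\,\gamma(x)\cdot Z\bigr).
\]
In these coordinates the two faces are glued by $\phi_x(Z)=\gamma(x)^{-1}\cdot Z'$. Finally,
\[
q(\phi_x(Z))=\gamma(x)^{-1}\cdot h(x,y)=y=q(Z),
\]
so $\phi_x$ maps each $G$-orbit to itself.
\end{proof}

\subsection{The signature}

\begin{proposition}\label{signature}
We have $\sign(N)=\pm16j$.
\end{proposition}

\begin{proof}
Let $C$ be the closure of $X\setminus N$. We first show that $\sign(C)=0$.

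By (i), the part of $C$ over $D_-$ is $D_-\times Y$. The part over $D_+$ consists of the points with $z\in Y_\infty$. On $Y_\infty$ the map $q_Y$ is induced by $q|_{S(E)}$, and $\Psi$ commutes with $Sp(1)\subset G$. Hence $\Psi\times\mathrm{id}_{D(\HH)}$ identifies this part with $D_+\times Y_\infty$.

Over $x\in S^3$ the two parts are glued by the diffeomorphism of $Y_\infty$ induced by $\phi_x$. Coning $\phi_x$ over $D(E)$ extends it to a homeomorphism of $Y$. Therefore $C$ is the complement of an open disc, namely the interior of $D_+\times D(E)$, in the total space of a topological $Y$-bundle over $S^4$. Such a total space has signature $0$ by \cite{CHS}. So $\sign(C)=0$, and Novikov additivity gives $\sign(N)=\sign(X)$.

Next we compute $\sign(X)$. The zero sets of the sections $h-\lambda q_Y$, $\lambda\in[0,1]$, all lie in the compact set $\{|y|\le1\}$. The map $h$ is proper and has degree $\pm1$ on each fibre. Hence $X$ is Poincar\'e dual in $\mathcal Y\times W$ to a generator of $H^5_c(W)$. Equivalently, the projection $X\to\mathcal Y$ has degree $\pm1$.

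The normal bundle of $X$ is $\pi^*\xi$. So the stable tangent bundle of $X$ is the pull-back of $T\mathcal Y-\pi^*\xi$. The signature theorem now gives
\begin{align*}
\pm\sign(X)&=\Bigl\langle L(T\mathcal Y)\cdot\bigl(1-\tfrac13\pi^*p_1(\xi)\bigr),[\mathcal Y]\Bigr\rangle\\
&=\sign(\mathcal Y)-\tfrac13\,p_1(\xi)[S^4]\cdot\sign(Y).
\end{align*}
We have $\sign(\mathcal Y)=0$, again by \cite{CHS}, and $\sign(Y)=1$. The claim follows from \eqref{pont}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
By Kervaire and Milnor \cite{KM}, a homotopy $(8k+3)$-sphere which bounds a stably parallelizable manifold of signature $8s$ is $s$ times the standard generator of $bP_{8k+4}$. By Propositions \ref{boundary} and \ref{signature}, the sphere $\Sigma_\phi=\partial N$ is therefore $\pm2j$ times this generator. Since $j\in\Z$ was arbitrary and the orientation can be reversed, every element of $2\,bP_{8k+4}$ arises in this way. Lemma \ref{orbit} provides the required metrics.
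\end{proof}

\begin{thebibliography}{FGKO}
\small

\bibitem[Be]{Be} M. Berger, \emph{Les vari\'et\'es riemanniennes homog\`enes normales simplement connexes \`a courbure strictement positive}, Ann. Scuola Norm. Sup. Pisa 15 (1961).

\bibitem[Bes]{Bes} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Br]{Br} G. E. Bredon, \emph{Regular $O(n)$-manifolds, suspension of knots, and knot periodicity}, Bull. Amer. Math. Soc. 79 (1973).

\bibitem[CW]{CW} S. Cappell, S. Weinberger, \emph{A geometric interpretation of Siebenmann's periodicity phenomenon}, in: Geometry and topology (Athens, Ga., 1985), Dekker, 1987.

\bibitem[CS]{CS} L. F. Cavenaghi, L. D. Speran\c{c}a, \emph{On the geometry of some equivariantly related manifolds}, Int. Math. Res. Not. (2020).

\bibitem[CDR]{CDR} L. M. Chaves, A. Derdzi\'nski, A. Rigas, \emph{A condition for positivity of curvature}, Bol. Soc. Brasil. Mat. 23 (1992).

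\bibitem[Ch]{Ch} J. Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. 8 (1973).

\bibitem[CDN]{CDN} Z. Chen, S. Deng, J. Ni, \emph{Positive sectional curvature on all smooth 13-spheres}, arXiv:2611.10535.

\bibitem[CDZ]{CDZ} Z. Chen, S. Deng, H. Zhang, \emph{Positive sectional curvature on a family of exotic fifteen-spheres}, arXiv:2610.03310.

\bibitem[CHS]{CHS} S. S. Chern, F. Hirzebruch, J.-P. Serre, \emph{On the index of a fibered manifold}, Proc. Amer. Math. Soc. 8 (1957).

\bibitem[DH]{DH} M. Davis, W.-C. Hsiang, \emph{Concordance classes of regular $U_n$ and $Sp_n$ actions on homotopy spheres}, Ann. of Math. 105 (1977).

\bibitem[DMR]{DMR} C. E. Dur\'an, A. Mendoza, A. Rigas, \emph{Blakers--Massey elements and exotic diffeomorphisms of $S^6$ and $S^{14}$ via geodesics}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem[FGKO]{FGKO} F. T. Farrell, Z. Gang, D. Knopf, P. Ontaneda, \emph{Sphere bundles with $1/4$-pinched fiberwise metrics}, Trans. Amer. Math. Soc. 369 (2017).

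\bibitem[GG1]{GG1} F. Galaz-Garc\'ia, \emph{Positive sectional curvature on the exotic 8-sphere and order-three homotopy 10-spheres}, arXiv:2609.38126.

\bibitem[GG2]{GG2} F. Galaz-Garc\'ia, \emph{Positive sectional curvature on exotic spheres in infinitely many dimensions}, arXiv:2610.31528.

\bibitem[GKS]{GKS} S. Goette, M. Kerin, K. Shankar, \emph{Highly connected 7-manifolds and non-negative sectional curvature}, Ann. of Math. 191 (2020).

\bibitem[GZ]{GZ} K. Grove, W. Ziller, \emph{Curvature and symmetry of Milnor spheres}, Ann. of Math. 152 (2000).

\bibitem[HLY]{HLY} Y.-H. He, Z. Liu, S.-T. Yau, \emph{Positive sectional curvature on all smooth 7-spheres}, arXiv:2609.29426.

\bibitem[KN]{KN} L. H. Kauffman, W. D. Neumann, \emph{Products of knots, branched fibrations and sums of singularities}, Topology 16 (1977).

\bibitem[Ka]{Ka} K. Kawakubo, \emph{Inertia groups of low dimensional complex projective spaces and some free differentiable actions on spheres, I}, Proc. Japan Acad. 44 (1968).

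\bibitem[KM]{KM} M. A. Kervaire, J. W. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. 77 (1963).

\bibitem[Pe]{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison Geometry, MSRI Publ. 30 (1997).

\bibitem[RW]{RW} P. Reiser, D. J. Wraith, \emph{A generalization of the Perelman gluing theorem and applications}, arXiv preprint, August 2023.

\bibitem[ST]{ST} L. J. Schwachh\"ofer, W. Tuschmann, \emph{Metrics of positive Ricci curvature on quotient spaces}, Math. Ann. 330 (2004).

\bibitem[SW]{SW} C. Searle, F. Wilhelm, \emph{How to lift positive Ricci curvature}, Geom. Topol. 19 (2015).

\bibitem[Sp]{Sp} L. D. Speran\c{c}a, \emph{Pulling back the Gromoll--Meyer construction and models of exotic spheres}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem[Wr]{Wr} D. J. Wraith, \emph{Exotic spheres with positive Ricci curvature}, J. Differential Geom. 45 (1997).

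\end{thebibliography}

\end{document}
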